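# Jacobians on singular symplectic varieties and K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a family of non-hyperelliptic curves whose relative Jacobian is isogenous to a rational Lagrangian fibration on an irreducible symplectic variety, possibly singular. We prove that the curves are the hyperplane sections of a K3 surface. No assumption is made on the base or on the degenerate fibres. If the transcendental cohomology has dimension at least 14, the family is a complete linear system, and this bound is sharp. For families that are not isotrivial, the K3 surface is already forced by the holomorphic forms of degrees two and four.

The main ingredient is local. To a complete family of curves on a germ of symplectic surface we attach a two-form on the base. It vanishes if and only if the curves are hyperplane sections of a projective surface. Hecke correspondences between the Picard varieties of the family provide both the germ and the vanishing.

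## 1. Introduction

Let $S\subset\mathbb P^g$ be a complex K3 surface of degree $2g-2$. Its smooth hyperplane sections are canonical curves of genus $g$, moving in a family of dimension $g$. By Mukai [Mu], the relative Picard variety of this family, in any degree, is open in a moduli space of sheaves on $S$ and carries a symplectic form. Beauville [Be] showed that its fibres are Lagrangian. These fibrations are the *Beauville–Mukai systems*.

Compactifying a Lagrangian fibration is a basic way to construct singular symplectic varieties, see [LLX, Sc]. It is therefore natural to ask which families of curves have a Jacobian admitting such a compactification. We show that, for non-hyperelliptic curves and irreducible symplectic varieties, a K3 surface is always responsible. We recall the earlier work before stating the results in §1.4.

### 1.1. Jacobian fibrations on smooth varieties

Suppose that the compactified Jacobian of a family of curves over $\mathbb P^g$, with mild degenerations, is a Lagrangian fibration on a hyperkähler manifold. Markushevich [Ma] proved that for $g=2$ it is a Beauville–Mukai system. Sawon proved the same for integral Gorenstein curves when the discriminant has degree greater than $4g+20$ [Sa1], and under further hypotheses for $g=3,4,5$ [Sa2]. These arguments use the smoothness of the total space, vector bundles on $\mathbb P^g$, and control of the singular curves.

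### 1.2. Irreducible symplectic varieties

A normal projective variety $X$ is *symplectic* if its smooth locus carries a symplectic form $\sigma$ which extends to a resolution. Following [GKP], it is *irreducible symplectic* if $\sigma$ generates the algebra of reflexive forms on every finite cover of $X$ that is étale in codimension one. Such covers are called *quasi-étale*. These varieties are the symplectic factors in the singular Beauville–Bogomolov decomposition [HP].

None of the three tools of §1.1 is available here, and the answer changes. Let $G$ be a finite group of symplectic projective automorphisms of a smooth $S$. Then $S^{[g]}/G$ is irreducible symplectic. It is birational to the degree $g$ Picard variety of a family of curves over $|\mathcal O_S(1)|/G$.

### 1.3. Rank two families

Let $\pi\colon\mathcal C\to B$ be a smooth proper family of curves of genus $g$ over a complex manifold of dimension $g$. A holomorphic two-form $\tau$ on $\mathcal C$ defines maps
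$$\kappa\colon T_bB\to H^0(C_b,K),\qquad v\mapsto \iota_{\tilde v}\tau|_{C_b},$$
where $\tilde v$ is any local lift of $v$. We call $(\mathcal C,\tau)$ a *rank two family* if $d\tau=0$, $\tau^2=0$, and $\kappa$ is everywhere bijective.

Hurtubise [Hu] showed that the curves of such a family lie on a germ of symplectic surface. The construction does not say whether this germ is algebraic. For a single curve, the related question of being a hyperplane section is governed by the Gaussian map, see [Wa2, ABS].

Summing $\tau$ over the points of a canonical divisor gives a two-form $\eta$ on $B$, see §2.2. We call it the *defect* of the family.

### 1.4. Main theorems

Let $\mathcal C\to B$ be a smooth projective family of non-hyperelliptic curves of genus $g\geqslant3$ over a smooth variety of dimension $g$. Put $J=\operatorname{Pic}^0(\mathcal C/B)$.

A *Jacobian model* is a projective variety birational to a torsor under an abelian scheme over $B$ isogenous to $J$. Any projective model of $\operatorname{Pic}^d(\mathcal C/B)$ is an example. For a surface $S\subset\mathbb P^g$, let $\Lambda$ be the dual projective space and let $\mathcal D\to\Lambda$ be the universal hyperplane section.

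**Definition 1.1.** The family *comes from a K3 surface* if, after shrinking $B$, there are

- a K3 surface $S\subset\mathbb P^g$ of degree $2g-2$, with at most Du Val singularities,
- a finite group $G$ of symplectic projective automorphisms of $S$,
- a connected étale $G$-cover $B'\to B$ and a dominant equivariant morphism $\varphi\colon B'\to\Lambda$,

such that $\mathcal C\times_BB'$ is equivariantly isomorphic to $\varphi^*\mathcal D$.

Let $T(X)$ denote the smallest rational Hodge substructure of $H^2$ of a resolution of $X$ whose complexification contains $H^{2,0}$.

**Theorem 1.2.** *Assume that some Jacobian model $X$ is an irreducible symplectic variety.*

*(a) The family comes from a K3 surface $S$.*

*(b) The group $G$ is a quotient of $\pi_1(X_{\rm reg})$, and $T(X)\cong T(S)$.*

*(c) Let $x_0,\dots,x_{r-1}$ be the singular points of $S$ of type $D$ or $E$, viewed as linear forms $u_i$ on $\Lambda$. If they are linearly independent, then for some $m$ we have*
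$$\mathbb C(B')\subset\mathbb C(\Lambda)\big((u_i/u_0)^{1/m}\,;\,0<i<r\big).$$
*In particular, if $r\leqslant1$ the family is birational to $\mathcal D/G\to\Lambda/G$.*

**Corollary 1.3.** *If moreover $\dim T(X)\geqslant14$, the family is birational to $\mathcal D\to\Lambda$. Thus every $\operatorname{Pic}^d(\mathcal C/B)$ is birational to a Beauville–Mukai system.*

Part (a) is deduced from a birational criterion, in which the canonical class plays no role.

**Theorem 1.4.** *Assume that the family is not isotrivial. Suppose that a smooth Jacobian model has $h^{2,0}=h^{4,0}=1$, and that its two-form satisfies $\sigma^g\neq0$. Then the family comes from a K3 surface.*

This rests in turn on a local statement.

**Theorem 1.5.** *Let $(\mathcal C,\tau)$ be an analytic rank two family of non-hyperelliptic curves. The following are equivalent.*

*(a) The defect vanishes.*

*(b) Locally on $B$, there are a normal surface $S\subset\mathbb P^g$ of degree $2g-2$ with $H^1(\mathcal O_S)=0$, a generator $\tau_S$ of $\omega_S$, and an open embedding $\varphi\colon B\to\Lambda$, such that $\mathcal C\cong\varphi^*\mathcal D$ and $\tau$ is the pullback of $\tau_S$.*

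In §7 we show that Theorem 1.2 fails for hyperelliptic curves, that Theorem 1.4 fails for isotrivial families, and that the number 14 cannot be lowered.

Two points are left open. We do not decide which of the covers in (c) occur when $r\geqslant2$. We also do not describe $\varphi$ when the points $x_i$ are dependent, which requires $r\geqslant 3$.

### 1.5. Main ideas

Adding $N$ points to a line bundle is a Hecke correspondence between Picard varieties. When $2g-2$ divides $N$, a power of the canonical bundle identifies source and target. The comparison of twists with long Hecke correspondences is used by Davison, Hennecart, Kinjo, Schiffmann and Vasserot [DHKSV] to prove $\chi$-independence. We need only an elementary version for holomorphic forms, proved in §3. It shows that $\sigma$ is a sum of copies of one form $\tau$ on $\mathcal C$, which has rank two and defect zero.

When the defect vanishes, the canonical divisors form an isotropic family of zero-cycles on Hurtubise's surface, as in Mumford's argument [Mum]. This family has one dimension too many to be immersed. Hence each general canonical divisor is the base locus of a one-parameter family of curves. An argument in the style of the Ward correspondence [War] then makes all the curves linearly equivalent.

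Globally, the resulting projective coordinates on $B$ solve an algebraic linear differential system, whose Galois group preserves the surface. Finally, $\varphi$ is controlled by the rank of $\sigma$ on divisors, compare [HO], and by derivations of negative degree, compare [Wa1].

### 1.6. Conventions

Varieties are irreducible and defined over $\mathbb C$, and we shrink $B$ freely. Projective spaces parametrize lines.

A rational form on a variety $Y$ is *regular* if it is holomorphic on a smooth projective model. Let $\Omega^k(Y)$ be the finite dimensional space of regular $k$-forms. We use two standard facts.

**(F1)** Regular forms are closed, and are holomorphic on the smooth locus of every model. They pull back to regular forms under morphisms of smooth varieties.

**(F2)** A rational form whose pullback by a dominant rational map is regular is itself regular. To see this, restrict to a multisection and take the trace.

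## 2. Rank two families and their surfaces

Let $(\mathcal C,\tau)$ be a rank two family with $g\geqslant 3$. For $p\in C_b$, let $\mathrm{ev}_p\in T_b^*B$ be the linear form $v\mapsto\kappa(v)(p)$, defined up to a scalar. These forms are nonzero and span $T^*_bB$.

### 2.1. The local surface

Let $\partial$ be a nonzero vertical vector at $p$. Then $\iota_\partial\tau$ is a nonzero multiple of $\pi^*\mathrm{ev}_p$. So $\tau$ has constant rank two, and $\mathcal F=\ker\tau$ is a foliation of rank $g-1$ containing no nonzero vertical vector. The map $d\pi$ gives an exact sequence
$$0\to\mathcal F\to\pi^*T_B\xrightarrow{\ \kappa\ }\omega_{\mathcal C/B}\to0.\tag{2.1}$$

The next lemma is due to Hurtubise [Hu].

**Lemma 2.1.** *After replacing $B$ by a small ball around a point $0$, there are a complex surface $Q$ with a symplectic form $\tau_Q$ and a holomorphic submersion $q\colon\mathcal C\to Q$ such that $\tau=q^*\tau_Q$. The map $q$ embeds each $C_b$, with normal bundle $K_{C_b}$, and distinct fibres have distinct images.*

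*Proof.* Choose a $C^\infty$ complement to $TC_0\oplus\mathcal F$ in $T\mathcal C|_{C_0}$. Let $Q$ be a small disc bundle in it, embedded in $\mathcal C$. It is a transversal to $\mathcal F$, so it inherits a complex structure and a symplectic form.

The leafwise exponential map identifies a neighbourhood of $C_0$ in $\mathcal F|_Q$ with a neighbourhood of $C_0$ in $\mathcal C$. This defines $q$. It embeds $C_0$, hence the nearby fibres.

The form $\tau_Q$ identifies the normal bundle of $q(C_b)$ with $K_{C_b}$, and the displacement of this curve in the direction $v$ with $\kappa(v)$. Choose $g$ points of $C_0$ with independent forms $\mathrm{ev}_p$, and discs in $Q$ transverse to $C_0$ at these points. The intersections of $q(C_b)$ with the discs are local coordinates on $B$. This proves the last claim. ∎

### 2.2. The defect

The manifold
$$\mathbb P(\mathcal F)=\{(b,[v],p)\,;\,\kappa(v)(p)=0\}$$
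is finite of degree $2g-2$ over $\mathbb P(T_B)$. Pull $\tau$ back to $\mathbb P(\mathcal F)$ and take its trace. We get a holomorphic two-form on the projective bundle $\mathbb P(T_B)$. It is the pullback of a unique form $\eta$ on $B$, which is by definition the *defect*.

Let $P^\circ\subset\mathbb P(T_B)$ be the open set where $\kappa(v)$ has simple zeros. Locally on $P^\circ$ these zeros define maps $p_1,\dots,p_{2g-2}$ to $\mathcal C$, and the pullback of $\eta$ is $\sum_ip_i^*\tau$.

## 3. Hecke operators on holomorphic forms

In this section $\mathcal C\to B$ is an algebraic family as in §1.4.

### 3.1. Independence of the model

Let $X$ be a Jacobian model. The underlying torsor has finite order after shrinking $B$. Multiplying by this order and applying an isogeny gives a dominant, generically finite map $\varpi\colon X\dashrightarrow J$ over $B$.

**Lemma 3.1.** *The map $\varpi^*\colon\Omega^k(J)\to\Omega^k(X)$ is bijective.*

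*Proof.* Let $P$ be an abelian scheme and let $t$ be the translation by a section of order $m$. The endomorphism $[m]^*$ of $\Omega^k(P)$ is injective, hence bijective. Since $[m]\circ t=[m]$, it follows that $t^*=\mathrm{id}$.

After a finite étale base change, $\varpi$ becomes the quotient by a finite group of such translations. So every regular form on $X$ descends to a rational form on $J$. The latter is regular by (F2). ∎

### 3.2. The Hecke operators

Let $\mathcal C^N$ be the $N$-th fibre power over $B$, with projections $p_i$. For $N=n(2g-2)$ with $n\geqslant 1$, set
$$a_N\colon\mathcal C^N\to J,\qquad(p_1,\dots,p_N)\mapsto\mathcal O\Big(\sum_ip_i\Big)\otimes K^{-n}.$$

**Lemma 3.2.** *Let $n\geqslant2$ and $\alpha\in\Omega^k(\mathcal C)$. There is a unique form $T_N\alpha\in\Omega^k(J)$ such that $a_N^*T_N\alpha=\sum_ip_i^*\alpha$.*

*Proof.* By (F2), the sum descends to a regular form on the relative symmetric power. Since $N\geqslant2g-1$, this symmetric power is a bundle of projective spaces over $J$. So the form descends to $J$, and is regular by (F2) again. ∎

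### 3.3. The rank two structure

**Proposition 3.3.** *Assume that $\Omega^2(J)=\mathbb C\sigma$, that $\dim\Omega^4(J)=1$, and that $\sigma^g\ne0$. After shrinking $B$, there is a form $\tau\in\Omega^2(\mathcal C)$ with the following properties.*

*(a) We have $a_N^*\sigma=\sum_ip_i^*\tau$ for every positive multiple $N$ of $2g-2$.*

*(b) The pair $(\mathcal C,\tau)$ is a rank two family with zero defect.*

*Moreover $[2]^*\sigma=2\sigma$, and $J$ has no abelian subscheme other than $0$ and $J$.*

*Proof.* Locally on $B$, pull $\sigma$ back to the vector bundle $\operatorname{Lie}J$, with fibre coordinates $v_i$ and base coordinates $b_j$. Give $v_i$ and $dv_i$ weight one. Since $\sigma$ is an eigenvector of $[2]^*$, it is homogeneous of some weight $w$.

The top degree form $\sigma^g$ has a coefficient which is constant on the compact fibres, so it has weight $g$. Hence $w=1$, that is,
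$$\sigma=\sum a_{ij}(b)\,db_j\wedge dv_i+\sum c_{ijk}(b)\,v_i\,db_j\wedge db_k.\tag{3.1}$$
We shrink $B$ so that $(a_{ij})$ is invertible.

Formula (3.1) shows that $\sigma$ vanishes on the zero section. It also shows that $\sigma$ is additive: $(f+f')^*\sigma=f^*\sigma+f'^*\sigma$ for any two $B$-morphisms $f,f'$ from a smooth variety to $J$.

If $f$ is an endomorphism of $J$, then $f^*\sigma=c\,\sigma$ for some constant $c$. By (3.1), $f$ acts on $\operatorname{Lie}J$ as the scalar $c$. So $\operatorname{End}(J)$ is a domain, and Poincaré reducibility gives the last claim.

Define $j\colon\mathcal C\to J$ by $j(p)=\mathcal O((2g-2)p)\otimes K^{-1}$, and put $\tau=j^*\sigma/(2g-2)$. We have $\sum_ij\circ p_i=(2g-2)\,a_N$, so (a) follows from additivity. The map $\kappa$ is bijective, because $(a_{ij})$ is invertible and $j$ induces an isomorphism on the one-forms of each fibre.

Next, take $N=4g-4$. Then $T_N(\tau^2)=c\,\sigma^2$ for some constant $c$, that is,
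$$\sum_ip_i^*\tau^2=c\,\Big(\sum_ip_i^*\tau\Big)^2.$$
Contract with vertical vectors $\partial_1,\partial_2$ along the first two factors. The left hand side gives zero. The right hand side gives $c$ times a nonzero multiple of $\mathrm{ev}_{p_1}\wedge\mathrm{ev}_{p_2}$. Hence $c=0$. Restricting to the small diagonal, we get $\tau^2=0$.

Finally, take $N=2g-2$. The map $a_N$ sends canonical divisors to the zero section. By (a), the defect vanishes. ∎

## 4. Proof of Theorem 1.5

Assume (b). Along a general line of hyperplanes with tangent vector $v$, the zeros of $\kappa(v)$ are the base points of the line. They do not move in $S$, so $\iota_v\eta=0$. This proves (a).

For the rest of the section, assume that $\eta=0$. Let $q\colon\mathcal C\to Q$ be as in Lemma 2.1. We also write $C_b$ for the curve $q(C_b)\subset Q$.

### 4.1. Pencils

**Lemma 4.1.** *The distribution $\ell=\bigcap_i(dp_i)^{-1}(\mathcal F)$ on $P^\circ$ is a line field. At $(b,[v])$ it projects isomorphically onto $\mathbb Cv\subset T_bB$.*

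*Proof.* The distribution $\ell$ is the kernel of the differential of the locally defined map
$$\delta=(q\circ p_1,\dots,q\circ p_{2g-2})\colon P^\circ\to Q^{2g-2}.$$
The target is symplectic of dimension $4g-4$, and its form pulls back to $\eta=0$. So $d\delta$ has rank at most $2g-2$. Since $\dim P^\circ=2g-1$, we have $\ell\neq0$ at every point.

Let $\zeta\in\ell$ project to $w\in T_bB$. By (2.1), $\kappa(w)$ vanishes at all the zeros of $\kappa(v)$. Hence $w\in\mathbb Cv$.

If $w=0$, each $dp_i(\zeta)$ is vertical and lies in $\mathcal F$, so it is zero. Then $\zeta$ is a tangent vector to $|K_{C_b}|$ which does not move the divisor, so $\zeta=0$. ∎

We call the projections to $B$ of the integral curves of $\ell$ *pencils*. All the curves of the pencil through $(b,[v])$ pass through the zeros of $\kappa(v)$. If the family and $\tau$ are algebraic, the definition shows that $\ell$ is algebraic.

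**Lemma 4.2.** *For all $b,b'\in B$ we have $\mathcal O_Q(C_{b'})|_{C_b}\cong K_{C_b}$.*

*Proof.* Fix $b$. The map $b'\mapsto\mathcal O_Q(C_{b'})|_{C_b}$ is holomorphic from $B$ to $\operatorname{Pic}^{2g-2}(C_b)$.

Suppose that $b'\ne b$ lies on the pencil through $(b,[v])$. Then $C_{b'}\cap C_b$ contains the divisor of $\kappa(v)$, and equals it for degree reasons. So the map takes the value $K_{C_b}$ at $b'$.

These pencils have parametrizations $b+tv+O(t^2)$ which depend holomorphically on $v$. Therefore they cover a nonempty open subset of $B$, and the map is constant. ∎

### 4.2. Linear equivalence

For a line bundle $M$ on $Q$, call a section of $q^*M$ *flat* if it is locally pulled back from $Q$.

**Lemma 4.3.** *If $M$ is trivial on every $C_b$, then $q^*M$ has a nowhere vanishing flat section.*

*Proof.* The bundle $q^*M$ is pulled back from the ball $B$, so it has a nowhere vanishing section $s$. The logarithmic derivative of $s$ along the leaves is a leafwise closed section $\theta$ of $\mathcal F^*$.

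Restrict the dual of (2.1) to $C_b$. The map $H^1(K^{-1})\to T_b^*B\otimes H^1(\mathcal O)$ is dual to the multiplication map
$$H^0(K)\otimes H^0(K)\to H^0(K^2).$$
The latter is surjective by Noether's theorem [ACGH, Ch. III, §2]. Hence $H^0(C_b,\mathcal F^*)=T^*_bB$, and $\theta$ is the restriction to $\mathcal F$ of $\pi^*\beta$ for a holomorphic one-form $\beta$ on $B$.

Since $\theta$ is leafwise closed, $d\beta$ vanishes on each hyperplane $\ker\mathrm{ev}_p$. In other words $d\beta\wedge\mathrm{ev}_p=0$ for all $p$. The forms $\mathrm{ev}_p$ span $T_b^*B$ and $g\geqslant3$, so $d\beta=0$. Write $\beta=df$. Then $e^{-f}s$ is flat. ∎

Set $L=\mathcal O_Q(C_0)$, and let $W$ be the space of flat sections of $q^*L$. By Lemmas 4.2 and 4.3, for each $b$ there is a section $s_b\in W$ with divisor $q^{-1}(C_b)$.

### 4.3. The projective surface

Fix $b$. Let $E_k$ be the space of germs of flat sections of $q^*L^k$ along $\pi^{-1}(b)$. A flat germ which vanishes on this fibre is divisible by $s_b$. So we have exact sequences
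$$0\to E_{k-1}\xrightarrow{\ s_b\ }E_k\to H^0(C_b,K^k).$$
For $k<0$, every element of $E_k$ is divisible by all powers of $s_b$, hence is zero. Therefore
$$\dim E_k\leqslant\sum_{i=0}^kh^0(C_b,K^i).\tag{4.1}$$

In particular $\dim W\leqslant g+1$, and the kernel of $W\to H^0(C_b,K)$ is $\mathbb Cs_b$. The map $\varphi(b)=[s_b]$ from $B$ to $\Lambda=\mathbb P(W)$ is holomorphic, being given by the kernel of a bundle map of constant rank. It is injective by Lemma 2.1. Hence $\dim W=g+1$, the map $\varphi$ is an open embedding, and $W$ surjects onto each $H^0(C_b,K)$.

Thus $W$ defines a map $\Phi\colon\mathcal C\to\mathbb P(W^*)$, which embeds $C_b$ canonically in the hyperplane $s_b=0$. Locally, $\Phi$ is the composition of $q$ with an immersion, because $s_b$ vanishes to first order along $C_b\subset Q$.

Let $S$ be the Zariski closure of $\Phi(\mathcal C)$, and let $R$ be its homogeneous coordinate ring. This ring is a domain, and $R_k\subset E_k$. By Noether's theorem, $R/s_bR$ surjects onto the canonical ring of $C_b$. Hence $\dim R_k$ is at least the right hand side of (4.1). So equality holds for all $k$, and
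$$R/s_bR\cong\bigoplus_{k\geqslant0}H^0(C_b,K^k).$$

The canonical ring is Gorenstein of dimension two, with $a$-invariant $1$. So $R$ is Gorenstein of dimension three, with $a$-invariant $0$. Thus $S$ is a surface of degree $2g-2$ with $\omega_S\cong\mathcal O_S$ and $H^1(\mathcal O_S)=0$, and the curves $\Phi(C_b)$ are scheme-theoretic hyperplane sections. Since they are smooth, $S$ has finitely many singular points, and is normal.

Let $\tau_S$ generate $\omega_S$. Then $\Phi^*\tau_S/\tau$ is a nonzero element of $E_0=\mathbb C$. Rescaling $\tau_S$ completes the proof. ∎

**Remark 4.4.** The map $\Phi$ is determined by $\varphi$. Indeed, $\Phi(p)$ is the hyperplane of $\Lambda$ through $\varphi(b)$ with tangent space $d\varphi(\ker\mathrm{ev}_p)$. Moreover $\varphi$ maps pencils to lines, since the lifts of lines to $P^\circ$ are tangent to $\ell$.

## 5. Proof of Theorem 1.4

By Lemma 3.1 and Proposition 3.3, we have an algebraic rank two family $(\mathcal C,\tau)$ with zero defect. Apply Theorem 1.5 on a ball $B^\circ\subset B$. We obtain $S$, $\tau_S$, $\varphi$ and $\Phi$. Set
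$$H=\{\gamma\in\mathrm{SL}(W)\,;\,\gamma S=S,\ \gamma^*\tau_S=\tau_S\}.$$

### 5.1. Automorphisms of the surface

**Lemma 5.1.** *The algebraic group $H$ is finite.*

*Proof.* Suppose not. Since $S$ is irreducible and spans $\mathbb P^g$, it carries a nonzero vector field $\xi$ preserving $\tau_S$. The form $\alpha=\iota_\xi\tau_S$ on $S_{\rm reg}$ is closed.

If $\alpha$ restricts to zero on a smooth hyperplane section, then $\xi$ is tangent to this curve, and so vanishes on it. Hence $\alpha$ has a nonzero class on a general section. This class is monodromy invariant over the locus of smooth sections in $\Lambda$.

By the theorem of the fixed part [De, §4.1], the invariant classes form a constant rational Hodge substructure. So $\mathbb V=R^1\pi_*\mathbb Q$ has a nonzero constant Hodge substructure over $B^\circ$. By analytic continuation, the same holds over the universal cover of $B$.

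The sum of all such substructures is stable under $\pi_1(B)$, so it is a subvariation of $\mathbb V$. By the last claim of Proposition 3.3, it equals $\mathbb V$. Then the period map is constant, and the family is isotrivial by Torelli's theorem. This is a contradiction. ∎

### 5.2. The differential system

Choose étale coordinates $z_1,\dots,z_g$ on $B$. Lift $\varphi$ to a map $y\colon B^\circ\to W\cong\mathbb C^{g+1}$, normalized so that the matrix $U=(y,\partial_1y,\dots,\partial_gy)$ has determinant one. As in the classical theory of Schwarzian systems [Yo], write
$$\partial_i\partial_jy=\sum_k\Gamma_{ij}^k\,\partial_ky+P_{ij}\,y.$$
The normalization gives $\sum_k\Gamma^k_{ik}=0$.

**Lemma 5.2.** *The functions $\Gamma_{ij}^k$ and $P_{ij}$ are rational on $B$.*

*Proof.* The map $\varphi$ sends a curve $z(t)$ to a line if and only if $z''+\Gamma(z',z')$ is proportional to $z'$. The line field $\ell$ is algebraic. So Remark 4.4 shows that $v\wedge\Gamma(v,v)$ is a rational function of $(z,v)$.

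The linear map $\Gamma\mapsto(v\mapsto v\wedge\Gamma(v,v))$ is injective on trace-free symmetric tensors. Indeed, a tensor in its kernel has the form $\Gamma(v,v)=\lambda(v)v$, whose trace is $(g+1)\lambda/2$. Hence $\Gamma$ is rational.

For $l\neq i$, compare the coefficients of $\partial_ly$ in the identity $\partial_l\partial_i\partial_jy=\partial_i\partial_l\partial_jy$. This expresses $P_{ij}$ as a polynomial in $\Gamma$ and its derivatives. ∎

After shrinking $B$, we therefore have $dU=U\Theta$ for a matrix $\Theta$ of algebraic one-forms on $B$.

**Lemma 5.3.** *The entries of $U$ are algebraic over $\mathbb C(B)$, and every conjugate of $U$ has the form $\gamma U$ with $\gamma\in H$.*

*Proof.* Let $Z\subset B\times\mathrm{SL}_{g+1}$ be the Zariski closure of the graph of $U$. It is irreducible. The horizontal vector fields of the system are algebraic and tangent to the graph, so they preserve $Z$. Consequently, if $b\in B^\circ$ and $(b,\gamma U(b))\in Z$, then $Z$ contains the graph of $\gamma U$.

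The recipe of Remark 4.4 defines a morphism $\Psi\colon\mathcal C\times_BZ\to\mathbb P(W^*)$. Over the graph of $\gamma U$ it restricts to $\gamma\circ\Phi$.

By Zariski density, $\Psi$ takes values in $S$. For the same reason, $\Psi^*\tau_S$ and $\tau$ agree on the horizontal lifts of vector fields on $\mathcal C$, over $\Psi^{-1}(S_{\rm reg})$. Restricting to the graph of $\gamma U$ gives first $\gamma S=S$, and then $\gamma^*\tau_S=\tau_S$.

So $\gamma\in H$. By Lemma 5.1, the map $Z\to B$ is generically finite, which proves both claims. ∎

### 5.3. End of the proof

By Lemma 5.3, the coordinates of $\varphi$ generate a finite Galois extension of $\mathbb C(B)$. Its group $G$ embeds in the image of $H$ in $\mathrm{PGL}(W)$. Let $B'\to B$ be the corresponding cover.

Then $\varphi$ is an equivariant algebraic map $B'\to\Lambda$. By Remark 4.4, $\Phi$ is an equivariant algebraic map $\mathcal C\times_BB'\to S$, and it identifies the family with $\varphi^*\mathcal D$.

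The form $\Phi^*\tau_S=\tau$ is regular, so $\tau_S$ is regular by (F2). Since $\tau_S$ generates $\omega_S$, the singularities of $S$ are Du Val. Since $H^1(\mathcal O_S)=0$, the minimal resolution $\widetilde S$ is a K3 surface. ∎

## 6. The case of symplectic varieties

In this section we prove Theorem 1.2 and Corollary 1.3. Let $X$ be an irreducible symplectic Jacobian model. Regular forms on $X$ are reflexive, so the hypotheses of Proposition 3.3 hold by Lemma 3.1.

Given a Galois cover $B'\to B$ with group $G$, let $X'$ be the normalization of $X$ in the field $\mathbb C(X)\otimes_{\mathbb C(B)}\mathbb C(B')$. The group $G$ acts on $X'$, with quotient $X$. A prime divisor $E\subset X'$ is finite over a divisor of $X$, at whose general point $X$ is smooth and symplectic. Therefore
$$\operatorname{rank}(\sigma|_E)=2g-2.\tag{6.1}$$

### 6.1. Proof of Theorem 1.2(a)

By Theorem 1.4, it is enough to exclude isotrivial families. So suppose that $\mathcal C\times_BB'=C\times B'$, with $G\subset\operatorname{Aut}(C)$ acting diagonally. Since $[2]^*\sigma=2\sigma$, on $\operatorname{Jac}(C)\times B'$ we have
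$$\sigma=\sum_i\beta_i\wedge\omega_i,$$
where $(\omega_i)$ is a basis of $H^0(C,K)$ and $\beta_i\in\Omega^1(B')$. All these forms pull back to regular forms on $X'$.

Suppose that an element $\gamma\neq1$ of $G$ fixes a divisor $E\subset X'$ pointwise. Choose the $\omega_i$ to be eigenvectors of $\gamma$. Those whose eigenvalue is not $1$ restrict to zero on $E$. By (6.1), the invariants of $\gamma$ in $H^0(C,K)$ have dimension at least $g-1$.

So $C/\langle\gamma\rangle$ has genus at least $g-1$. Also $\gamma$ fixes a hyperplane of the canonical space pointwise, so it has a fixed point on $C$. The Riemann–Hurwitz formula gives $2g-2>2(2g-4)$, which contradicts $g\geqslant3$.

Hence $X'\to X$ is quasi-étale. But $X'$ carries the nonzero one-forms $\omega_i$, which is impossible because $X$ is irreducible symplectic. ∎

### 6.2. Proof of Theorem 1.2(b)

From now on $S$, $G$, $B'$ and $\varphi$ are those of §5.3. Let $\psi\colon X'\dashrightarrow\Lambda$ be the induced equivariant map. It is defined at the general point of every divisor.

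Put $N=4g-4$. The map $a_N$ is surjective. Form the fibre product of $X'$ and $\mathcal C^N\times_BB'$ over $J\times_BB'$, and take a suitable smooth projective model $Y$ of a component dominating $X'$. We get a surjective morphism $Y\to X'$, a morphism $Y\to\Lambda$ lifting $\psi$, and morphisms $y_1,\dots,y_N\colon Y\to\widetilde S$.

Each $y_i$ maps the fibre over $\lambda\in\Lambda$ into the curve cut out by $\lambda$. By Proposition 3.3(a),
$$\sigma|_Y=\sum_iy_i^*\tau_S.\tag{6.2}$$

The Hodge structure $T(S)$ is simple. So (6.2) shows that $\sum_iy_i^*$ maps it isomorphically onto the smallest Hodge substructure of $H^2(Y,\mathbb Q)$ containing $\sigma|_Y$. This substructure is also isomorphic to $T(X)$.

**Lemma 6.1.** *For every prime divisor $E\subset X'$ we have $\dim\psi(E)\geqslant g-1$.*

*Proof.* Choose a subvariety of $Y$ which is dominant and generically finite over $E$. By (6.2), $\sigma$ vanishes on its general fibres over $\Lambda$, since $\tau_S$ vanishes on curves. So the general fibres of $\psi|_E$ are isotropic. By (6.1) they have dimension at most $g$. ∎

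Suppose that an element $\gamma\ne1$ of $G$ fixes a divisor of $X'$ pointwise. By Lemma 6.1 it fixes a hyperplane of $\Lambda$ pointwise. Having finite order, it then fixes a hyperplane of $\mathbb P^g$ pointwise, hence a curve on $S$. This is impossible for a nontrivial symplectic automorphism of finite order.

Thus $X'\to X$ is quasi-étale. By purity it is étale over $X_{\rm reg}$, which proves (b). ∎

### 6.3. Proof of Theorem 1.2(c)

**Lemma 6.2.** *Let $E\subset X'$ be a prime divisor dominating a prime divisor $D\subset\Lambda$. Assume that $D$ is none of the hyperplanes $u_i=0$ with $i<r$. Then a local equation $s$ of $D$ has order one along $E$.*

*Proof.* A general hyperplane in $D$ cuts out a curve with at most nodes. Indeed, if this curve is singular, there are two cases.

- The divisor $D$ is the dual variety of $S$. By biduality the curve has one node, at a smooth point of $S$.
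- The divisor $D$ consists of the hyperplanes through a point of type $A$. The curve has a node there, and is smooth elsewhere by Bertini's theorem.

Let $\Delta\subset\Lambda$ be a small polydisc around a general point of $D$, with coordinates $\lambda_i$. The forms $\omega_i=\kappa(\partial/\partial\lambda_i)$ are Poincaré residues of multiples of $\tau_S$. So they extend to sections of $\omega_{\mathcal D/\Lambda}$ over $\Delta$. Since the degeneration is nodal, the integrals $\int_{C_\lambda}\omega_i\wedge\overline{\omega_j}$ are $O(|\log|s||)$.

By (3.1), the pushforward to $\Delta$ of the measure $|\sigma^g|^2$ on $X'$ is a constant multiple of
$$\Big|\det\Big(\int_{C_\lambda}\omega_i\wedge\overline{\omega_j}\Big)\Big|\cdot|d\lambda|^2 .$$
Hence $|s|^{-2+\varepsilon}|\sigma^g|^2$ is integrable on $\psi^{-1}(\Delta)$ for every $\varepsilon>0$.

Since $X'\to X$ is quasi-étale, $\sigma^g$ does not vanish at a general point of $E$. So integrability near such a point forces $\operatorname{ord}_E(s)=1$. ∎

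Complete $u_0,\dots,u_{r-1}$ to a system of linear coordinates $u_0,\dots,u_g$ on $W$. Let $F_0=\mathbb C(B')(u_0)$. This is a finite extension of $\mathbb C(u_0,\dots,u_g)$, and we let $m$ be the factorial of its degree. Put
$$w_i=u_i^{1/m}\quad(i<r),\qquad w_i=u_i\quad(i\geqslant r),\qquad A=\mathbb C[w_0,\dots,w_g].$$

Let $F$ be a compositum of $F_0$ and $\operatorname{Frac}A$. Derivations of $A$ extend uniquely to $F$. An element of $F$ has *degree* $d$ if it is an eigenvector of $\sum_iu_i\,\partial/\partial u_i$ with eigenvalue $d$.

Let $\mathcal V$ be the set of valuations of $F$ which lie over a height one prime of $A$ and are unramified over it. Let $A'\subset F$ be the intersection of their valuation rings. This ring contains the integral closure of $A$. It is stable under the derivations $\partial/\partial w_i$, because the valuations are unramified.

**Lemma 6.3.** *The ring $A'$ has no nonzero element of negative degree.*

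*Proof.* Let $f$ be such an element. Its norm to $F_0$ has the form $hu_0^{-k}$, with $h\in\mathbb C(B')^\times$ and $k$ a positive integer.

Let $E\subset X'$ be a prime divisor. If $E$ dominates $\Lambda$, then $\operatorname{ord}_E$ is trivial on $\mathbb C(B')$. Otherwise $E$ dominates a divisor $D$, by Lemma 6.1. It then defines a valuation of $F_0$ over the homogeneous prime of $D$.

Every extension of this valuation to $F$ belongs to $\mathcal V$. If $D$ is one of the $r$ special hyperplanes, this is Abhyankar's lemma. Otherwise it follows from Lemma 6.2. So $hu_0^{-k}$ is integral at this valuation.

It follows that, for every form $a$ of degree $k$ in the $u_i$, the rational function $h\,a/u_0^k$ has no pole on $X'$. Since $X'$ is normal and projective, all these functions are constant. This is absurd. ∎

Now let $h\in\mathbb C(B')$. Choose a nonzero form $a$ in the $u_i$ such that $ah$ is integral over $A$. Each derivation $\partial/\partial w_i$ lowers degrees by at least $1/m$. By Lemma 6.3, all derivatives of $ah$ of sufficiently high order vanish. Hence $ah\in A$.

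So $\mathbb C(B')$ lies in the degree zero part of $\operatorname{Frac}A$. This is the field in the statement, and it equals $\mathbb C(\Lambda)$ if $r\leqslant1$. ∎

### 6.4. Proof of Corollary 1.3

By Theorem 1.2(b), the Picard number of $\widetilde S$ is at most $8$. Each point of type $D$ or $E$ contributes at least four exceptional curves, all orthogonal to the hyperplane class. Hence $r\leqslant1$.

A projective K3 surface with a nontrivial symplectic automorphism of finite order has Picard number at least $9$, by Nikulin [Ni]. Hence $G=1$, and Theorem 1.2(c) applies. ∎

## 7. Examples

### 7.1. The bound in Corollary 1.3

Let $S$ be a K3 surface of Picard number $9$ with a symplectic involution, embedded by an invariant very ample linear system. Let $G=\mathbb Z/2$. The variety $X=S^{[g]}/G$ is an irreducible symplectic Jacobian model of $\mathcal D/G\to\Lambda/G$, and $\dim T(X)=13$.

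The total space $\mathcal D/G$ has a unique regular two-form up to scalar. So the family determines its pencils, and hence determines the chart $\varphi$ up to a projective transformation. This chart is two-valued on $\Lambda/G$. Therefore the family is not birational to the family of all hyperplane sections of a K3 surface.

### 7.2. Isotrivial and hyperelliptic families

Let $C$ be a curve of genus three, and let $G\subset\operatorname{Aut}(C)$ act irreducibly on $V=H^0(C,K)$. Let $A$ be an abelian threefold on which $G$ acts with $\Omega^1(A)\cong V^*$. Over the free locus, consider the family
$$\mathcal C=(C\times A)/G\to A/G.$$

The representation $\Lambda^2V^*$ is irreducible of dimension three. So $\Omega^2(\mathcal C)$ is spanned by the canonical element $\tau$ of $V^*\otimes V$.

The leaves of $\tau$ in $\{p\}\times A$ are the translates of the analytic subgroup tangent to $\ker\mathrm{ev}_p$. For very general $p$ they are not algebraic, since $A$ has only countably many abelian subvarieties. So $\mathcal C$ is not a generically finite base change of the quotient of a linear system on a K3 surface by a finite symplectic group.

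**Example 7.1.** Let $C$ be the Klein quartic and $G=\mathrm{PSL}_2(\mathbb F_7)$. Let $A=\operatorname{Jac}(C)$, with the action twisted by an outer automorphism of $G$. The invariants of $G$ in $\Lambda^2(V\oplus V^*)$ and in $\Lambda^4(V\oplus V^*)$ are one-dimensional, and the invariant two-form is nondegenerate. So Theorem 1.4 fails for isotrivial families.

**Example 7.2.** Let $C$ be the hyperelliptic curve $y^2=x^8+14x^4+1$. Its automorphism group $G=\mathbb Z/2\times\mathfrak S_4$ acts on $V$ as the group of signed permutation matrices. Hence $\operatorname{Jac}(C)$ is equivariantly isogenous to $E^3$ for some elliptic curve $E$. Take $A=E^3$.

Then $(E^3\times E^3)/G$ is a Jacobian model. It is birational to the Hilbert scheme of three points on the Kummer surface of $E\times E$. So Theorem 1.2 fails for hyperelliptic curves, even when $X$ is smooth.
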